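# Failure of spectral rigidity for magnetic Laplacians on arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

The Laplace eigenvalues of an arithmetic hyperbolic surface fluctuate much more than those of a random matrix, because many closed geodesics have the same length. A magnetic field gives these geodesics different phases, and it is natural to expect that this restores the rigidity predicted by Berry. We show that on the modular surface no constant field does so. For every real weight and every scalar multiplier system with discrete spectrum, the remainder in Weyl's law has mean square at least $T^{1/5-\epsilon}$, and the number variance in suitable mesoscopic windows grows like a power of $T$. The proof uses lowest eigenfunctions built from real powers of the Dedekind eta function and from theta series, the character of the Weil representation, and the large sieve. On compact surfaces derived from quaternion algebras we obtain power lower bounds for every twist with an eigenvalue below $3/16$, and for an open set of magnetic Schrödinger operators.

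## Table of Contents

1. Introduction and statement of results
2. The trace formula and twisted multiplicities
3. The number variance and the proofs of Theorems 1.1 and 1.2
4. Weights near an integer: Proof of Proposition 2.2
5. Theta series and the Weil representation
6. Weights near a half-integer: Proof of Proposition 2.3
7. Variable fields: Proof of Theorem 1.3
8. Examples

References

## §1. Introduction and statement of results

Let $\Gamma\subset \mathrm{SL}_2(\mathbb R)$ be a cofinite Fuchsian group containing $-I$, and let $M=\Gamma\backslash\mathbf H$ have area $|M|$. Consider an operator of Laplace type on $M$ with discrete spectrum $\lambda_j=1/4+t_j^2$, and let $N(t)$ count the eigenvalues in $[1/4,1/4+t^2]$. Write
$$S(t)=N(t)-N_0(t),$$
where $N_0$ is the quadratic polynomial in Weyl's law. Our results hold for any fixed quadratic polynomial, so its coefficients will not matter. The *number variance* is
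$$\Sigma^2(T,\delta)=\frac1T\int_T^{2T}|S(t+\delta)-S(t)|^2\,dt .$$
A window of length $\delta$ contains about $T\delta$ eigenvalues. For a generic chaotic system, the conjectures of Bohigas, Giannoni and Schmit [B-G-S] and Berry [Be] predict random matrix behavior when $1/T\leqslant\delta=o(1)$. In particular, they predict
$$\Sigma^2(T,\delta)\ll\log T. \tag{1.1}$$

The Laplacian of an arithmetic surface is the standard exception. Selberg showed that $S(T)=\Omega(T^{1/2}/\log T)$ for quaternion groups (see Chapter 2 of [He1]), and Luo and Sarnak [L-S] proved lower bounds of Poisson size for the number variance in long windows. Both arguments use the large multiplicities in the length spectrum. They also use the fact that geodesics of equal length enter the trace formula with the same sign.

A twist or a magnetic field preserves the multiplicities but destroys this positivity, and in general the classical Hecke operators no longer act. The question is whether random matrix behavior then returns. For sign twists on an arithmetic triangle, Aurich, Scheffler and Steiner [A-S-S] found numerically that it does at short and medium range. Braun and Haake [B-H] explained this by cancellation among geodesics of equal length; see also [B-G-G-S]. Random matrix variance for twisted Laplacians has been proved on average over large random surfaces by Naud [Na], Marklof and Monk [M-M], and Moy [Mo]. On a fixed arithmetic surface, Anantharaman [An] extended Selberg's argument to positive, non-unitary twists. We know of no earlier power lower bound for an individual non-congruence unitary twist.

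To state our results we need some notation. Let $|k|\leqslant1$ and take arguments in $(-\pi,\pi]$. A *multiplier system* of weight $k$ and dimension $D$ is a map $v:\Gamma\to \mathrm U(D)$ such that $J(\gamma,z)=v(\gamma)(cz+d)^k$ satisfies
$$J(\gamma\gamma',z)=J(\gamma,\gamma'z)J(\gamma',z),\qquad J(-I,z)=1.$$
The Laplacian in a constant magnetic field,
$$\Delta_k=-y^2(\partial_x^2+\partial_y^2)+iky\,\partial_x,$$
acts on the square integrable functions with $f(\gamma z)=v(\gamma)e^{ik\arg(cz+d)}f(z)$.

For $\Gamma=\mathrm{SL}_2(\mathbb Z)$ and $r\in\mathbb R$, define $v_r$ by
$$\eta^{2r}(\gamma z)=v_r(\gamma)(cz+d)^r\eta^{2r}(z),$$
where $\eta$ is the Dedekind eta function. Then $v_r$ depends on $r$ modulo $12$, and the scalar multiplier systems of weight $k$ are the $v_r$ with $r\equiv k \pmod 2$. Changing the weight by $2$ affects only finitely many eigenvalues, so the condition $|k|\leqslant 1$ is no restriction. The spectrum is discrete unless $v_r$ is trivial. Let $\|r\|$ be the distance from $r$ to $\mathbb Z$, and set
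$$\theta(r)=\max\bigl(1-2\|r\|,\ 3\|r\|-1\bigr)\geqslant\tfrac15 .$$

**Theorem 1.1.** *Let $r\in\mathbb R\setminus12\mathbb Z$, and let $k\equiv r\pmod 2$ with $|k|\leqslant1$. For $\Delta_k$ on $\mathrm{SL}_2(\mathbb Z)$ with multiplier $v_r$, every $\epsilon>0$ and all large $T$, we have*
$$\Sigma^2(T,\delta)\gg\delta^2\,T^{\theta(r)-\epsilon}\qquad\text{for }\ \frac1T\leqslant\delta\leqslant\frac1{\log T}.$$
*In particular,*
$$\frac1T\int_T^{3T}|S(t)|^2dt\gg T^{\theta(r)-\epsilon}\qquad\text{and}\qquad S(T)=\Omega(T^{1/10-\epsilon}).$$
*The implied constants depend only on $r$ and $\epsilon$.*

Thus (1.1) fails for every field strength, for instance at $\delta=T^{-1/11}$.

Now let $\Gamma$ be cocompact and *derived from a quaternion algebra*. This means that $\Gamma$ has finite index in the norm one group of an order in a quaternion algebra over a totally real field, ramified at all real places but one. Every cocompact arithmetic Fuchsian group has such a subgroup of finite index.

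**Theorem 1.2.** *Let $\Gamma$ be such a group and $v$ a multiplier system of weight $|k|\leqslant1$. Suppose that the lowest eigenvalue of $\Delta_k$ is $s_0(1-s_0)$ with $s_0>3/4$. Then, for all large $T$,*
$$\Sigma^2(T,\delta)\gg\delta^2\,T^{4s_0-3}\qquad\text{for }\ \frac1T\leqslant\delta\leqslant\frac1{\log T}.$$

The failure of (1.1) also survives perturbations for which there is no exact trace formula.

**Theorem 1.3.** *Let $\Gamma$ be as in Theorem 1.2, without elliptic elements. There are $m\in\mathbb N$ and $\epsilon_0>0$ with the following property. Let $A$ be a smooth real $1$-form on $M$ with $\|A\|_{C^m}<\epsilon_0$, let $V$ be any smooth real function, and put*
$$P=(d+iA)^*(d+iA)+V.$$
*Then there are $c>0$ and arbitrarily large $T$ for which the spectrum of $P$ satisfies*
$$\Sigma^2(T,\delta)\geqslant\delta^2\,T^{c}\qquad\text{for }\ T^{-c}\leqslant\delta\leqslant\frac1{\log T}.$$

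So (1.1) fails on an open set of magnetic Schrödinger operators on $M$. In all three theorems the metric is arithmetic, and the failure occurs in windows containing many eigenvalues. We make no assertion about generic metrics or about the spacings between neighboring eigenvalues.

The paper is organized as follows. In section 2 we introduce the twisted multiplicities and state two lower bounds for their mean square. In section 3 we adapt Selberg's argument to convert such bounds into Theorems 1.1 and 1.2. The first lower bound is proved in section 4, using the eigenfunction $y^{k/2}\eta^{2k}$ that Sarnak and Mozzochi [Sa], [Mz] applied to modular knots. That method gives nothing at half-integral weight, so in sections 5 and 6 we construct a lowest eigenfunction for each prime in a progression and combine these by the large sieve. Section 7 treats variable fields, and section 8 gives examples.

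## §2. The trace formula and twisted multiplicities

From now on, $\Gamma$ is either $\mathrm{SL}_2(\mathbb Z)$ or a group as in Theorem 1.2. We write $e(x)=e^{2\pi ix}$, $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\hat g(t)=\int g(u)e^{itu}du$.

The letter $n$ runs over the traces of $\Gamma$ that exceed $2$. These are integers of a totally real field, say of degree $d$, and their other conjugates lie in $[-2,2]$. Taking the norm of a difference gives
$$|n-n'|\geqslant4^{1-d}\qquad(n\neq n'). \tag{2.1}$$
An element of trace $n$ has length $\ell_n$, where $n=2\cosh(\ell_n/2)$. Define the *twisted multiplicity*
$$b_v(n)=\frac1{\sqrt{n^2-4}}\sum_{\{\gamma\}:\ \operatorname{tr}\gamma=n}\ell(\gamma_0)\operatorname{tr}v(\gamma). \tag{2.2}$$
The sum is over conjugacy classes, and $\ell(\gamma_0)$ is the length of the underlying primitive geodesic. For $L\geqslant3$ we put
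$$X=e^{L/2},\qquad B_v(L)=\sum_{|\ell_n-L|\leqslant1}|b_v(n)|^2 .$$
The traces in this sum satisfy $n\asymp X$, and there are $O(X)$ of them by (2.1).

Call $v$ *regular* if $\Gamma$ is cocompact, or if $\Gamma=\mathrm{SL}_2(\mathbb Z)$ and $1$ is not an eigenvalue of $v(U)$. In this case the spectrum is discrete. For even $g\in C_c^\infty(\mathbb R)$ and $|k|\leqslant1$, the Selberg trace formula ([He1], Chapter 4; [He2], Chapter 9) reads
$$
\begin{aligned}
\sum_j\hat g(t_j)={}&\frac{D|M|}{4\pi}\int_{\mathbb R}\hat g(t)\frac{t\sinh2\pi t}{\cosh2\pi t+\cos\pi k}\,dt+\sum_nb_v(n)g(\ell_n)\\
&+\int_{\mathbb R}g(u)\kappa(u)\,du-g(0)\log|\det(1-v(U))| .
\end{aligned}\tag{2.3}
$$
The last term is absent in the cocompact case. The function $\kappa$ collects the elliptic terms and the remaining parabolic term. It is a linear combination, with coefficients $O(D)$, of
$$\frac{\sinh(ku/2)}{\sinh(u/2)}\qquad\text{and}\qquad e^{(k-1)u/2}\,\frac{e^u-e^{2i\alpha}}{\cosh u-\cos2\alpha},$$
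where $\alpha\in(0,\pi)$ runs over finitely many angles depending on $\Gamma$. Hence $|\kappa|+|\kappa'|\ll D$, uniformly in $k$ and $v$. The density in the first integral is $O(1+|t|)$, also uniformly in $k$.

We need one more standard fact (see section 2 of [B-vE]). For $0\leqslant k\leqslant1$ the spectrum lies in $[\frac k2(1-\frac k2),\infty)$. The eigenfunctions with eigenvalue $\frac k2(1-\frac k2)$ are exactly the square integrable $y^{k/2}F(z)$, where $F$ is holomorphic and $F(\gamma z)=J(\gamma,z)F(z)$.

Fix a nonzero, even, nonnegative $\phi_0\in C_c^\infty(-\frac12,\frac12)$, and let $\phi=\phi_0*\phi_0$. Then $\hat\phi\geqslant0$ on $\mathbb R$, and $\hat\phi\geqslant\hat\phi(0)>0$ on $i\mathbb R$. Eigenvalues below $1/4$ are written $s_j(1-s_j)$ with $s_j>1/2$.

**Lemma 2.1.** *Let $v$ be regular and $L\geqslant3$.*

(i) *We have*
$$\sum_nb_v(n)\phi(\ell_n-L)=\sum_{\lambda_j<1/4}\hat\phi(t_j)X^{2s_j-1}+O_v(1).$$

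(ii) *Suppose that $\Gamma=\mathrm{SL}_2(\mathbb Z)$, that $0\leqslant k\leqslant1$, and that $\frac k2(1-\frac k2)$ is an eigenvalue. Then*
$$\operatorname{Re}\sum_nb_v(n)\phi(\ell_n-L)\geqslant\hat\phi(0)X^{1-k}+2\phi(0)\log|\det(1-v(U))|-CD,$$
*where $C$ depends only on $\phi$.*

**Proof:** For (i), take $g(u)=\phi(u-L)+\phi(u+L)$ in (2.3), so that $\hat g(t)=2\cos(Lt)\hat\phi(t)$. The real $t_j$ and the non-hyperbolic terms contribute $O_v(1)$.

For (ii), take $g(u)=\phi(u-L)+2\phi(u)+\phi(u+L)$. Then $\hat g(t)=4\cos^2(Lt/2)\hat\phi(t)$ is nonnegative at every $t_j$. We keep only $t_j=i(1-k)/2$, where $\hat g\geqslant\hat\phi(0)X^{1-k}$. The two integrals in (2.3) are $O(D)$, and $g(0)=2\phi(0)$. Finally $g(\ell_n)=\phi(\ell_n-L)$, because $\ell_n\geqslant\ell_3>1$. ∎

For the modular group we have
$$v_r(\gamma)=e^{\pi ir\Psi(\gamma)/6}\qquad(\operatorname{tr}\gamma>2),$$
where $\Psi$ is the integer-valued class invariant of Rademacher; see [R-G], [Sa], [B-vE]. For every real $r$, we write $b_r$ and $B_r$ for the quantities attached to $v_r$. Note that $b_{-r}=\overline{b_r}$ and $|b_r|\leqslant b_0$. The following two estimates are proved in sections 4 to 6.

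**Proposition 2.2.** *If $\|r\|<1/2$ and $\epsilon>0$, then $B_r(L)\gg X^{1-2\|r\|-\epsilon}$ for all large $L$.*

**Proposition 2.3.** *If $\|r\|>1/3$ and $\epsilon>0$, then $B_r(L)\gg X^{3\|r\|-1-\epsilon}$ for all large $L$.*

## §3. The number variance and the proofs of Theorems 1.1 and 1.2

Fix a real even $\Phi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$. For $L\geqslant3$ and $\tau\geqslant1$, put
$$G(u)=\Phi(u-L)+\Phi(u+L),\qquad H=\hat G,\qquad g_\tau(u)=2\cos(\tau u)G(u).$$
Then $H(t)=2\cos(Lt)\hat\Phi(t)$ and $\hat g_\tau(t)=H(t-\tau)+H(t+\tau)$. For real $x$ and every $K$,
$$H(x)\ll_K(1+|x|)^{-K},\qquad H'(x)\ll_KL(1+|x|)^{-K}. \tag{3.1}$$
Since $G$ vanishes near $0$, both $H$ and $H'$ are orthogonal to all polynomials.

Insert $g_\tau$ into (2.3). The density in the first integral is even, and equals $t+O(e^{-t})$ for $t\geqslant1$. By (3.1) and orthogonality, that integral is $O(1/\tau)$. Integration by parts gives $\int g_\tau\kappa\ll1/\tau$, and $g_\tau(0)=0$. Therefore
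$$\sum_j\hat g_\tau(t_j)=\sum_nb(n)g_\tau(\ell_n)+O\!\left(\frac{e^{C_0L}}{\tau}\right) \tag{3.2}$$
holds with $b=b_v$ and $C_0=0$. We allow $C_0>0$ for use in section 7.

**Proposition 3.1.** *Consider a spectrum with $N(t)\ll1+t^2$ and with finitely many eigenvalues below $1/4$. Suppose that (3.2) holds for all $L\geqslant 3$ and $\tau\geqslant1$, for some numbers $b(n)$ and some $C_0\geqslant0$. Put $B(L)=\sum_{|\ell_n-L|\leqslant1}|b(n)|^2$. There is $c_0>0$, depending only on $\Gamma$, such that*
$$\delta^2B(L)\ll\Sigma^2(T,\delta)+e^{2C_0L}T^{-2}$$
*whenever $T$ is large, $L\geqslant 3$, $e^{L/2}\leqslant c_0T$ and $0<\delta\leqslant1/\log T$.*

**Proof:** We take $c_0\leqslant1/e$, so that $L+2\leqslant2\log T$. Let $5T/4\leqslant\tau\leqslant7T/4+1$. The non-real $t_j$ contribute $O(e^{CL}T^{-K})$ to the left side of (3.2), for every $K$. The terms $H(t_j+\tau)$ with $t_j\geqslant0$ are negligible by (3.1). By partial summation, the remaining terms equal
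$$-\int_0^\infty H'(t-\tau)N(t)\,dt.$$
Write $N=N_0+S$. Using orthogonality for $N_0$, and (3.1) for the tails, we obtain
$$\sum_j\hat g_\tau(t_j)=-\int_{|x|\leqslant T/5}H'(x)S(\tau+x)\,dx+O(T^{-1}).$$

Put $\mathcal D(\tau)=\sum_nb(n)g_\tau(\ell_n)$ and $I=[5T/4,7T/4]$. Subtract the last formula at $\tau$ from the same formula at $\tau+\delta$. Since $\int|H'|\ll L$, Minkowski's inequality and (3.2) give
$$\frac1T\int_I|\mathcal D(\tau+\delta)-\mathcal D(\tau)|^2d\tau\ll L^2\,\Sigma^2(T,\delta)+e^{2C_0L}T^{-2}. \tag{3.3}$$

On the other hand,
$$\mathcal D(\tau+\delta)-\mathcal D(\tau)=\sum_\pm\sum_nb(n)\Phi(\ell_n-L)(e^{\pm i\delta\ell_n}-1)e^{\pm i\tau\ell_n}.$$
By (2.1), the frequencies $\pm\ell_n$ that occur are separated by $\gg e^{-L/2}$. For small $c_0$ the separation is at least $8\pi/T$. For real frequencies $\nu$ separated by at least $\varrho$, Montgomery and Vaughan [M-V] proved that
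$$\int_I\Bigl|\sum_\nu a_\nu e^{i\nu\tau}\Bigr|^2d\tau\geqslant\Bigl(|I|-\frac{2\pi}{\varrho}\Bigr)\sum_\nu|a_\nu|^2 .$$
Moreover $\delta\ell_n\leqslant2$, so $|e^{i\delta\ell_n}-1|\gg\delta L$. The left side of (3.3) is therefore $\gg\delta^2L^2B(L)$. ∎

**Proof of Theorem 1.1:** Choose $L$ with $X=c_0T$. Propositions 2.2 and 2.3 give $B_r(L)\gg T^{\theta(r)-\epsilon}$, where we may assume $\epsilon<1/5$. Apply Proposition 3.1 with $C_0=0$. The term $T^{-2}$ is at most $\delta^2$ and can be absorbed, which proves the first assertion. The others follow by taking $\delta=1/\log T$ and using $\Sigma^2(T,\delta)\leqslant\frac4T\int_T^{3T}|S|^2$. ∎

**Proof of Theorem 1.2:** Lemma 2.1(i) gives $\bigl|\sum_nb_v(n)\phi(\ell_n-L)\bigr|\gg X^{2s_0-1}$. The sum has $O(X)$ terms, so $B_v(L)\gg X^{4s_0-3}$ by Cauchy–Schwarz. Now apply Proposition 3.1 as before. ∎

## §4. Weights near an integer: Proof of Proposition 2.2

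We first find a progression of traces on which $|b_r(n)|$ depends only on $\|r\|$.

**Lemma 4.1.** *If $n\equiv3\pmod6$, then $|b_r(n)|=|b_{\|r\|}(n)|$.*

**Proof:** The multiplier $v_1$ is a character of $\mathrm{SL}_2(\mathbb Z)$ of order $12$. It is the product of a cubic character $\chi_3$ of $\mathrm{SL}_2(\mathbb Z/3)$ and a quartic character $\chi_4$ of $\mathrm{SL}_2(\mathbb Z/4)$.

Let $\gamma$ have trace $n$. By Cayley–Hamilton, $\gamma^2\equiv-I\pmod3$, so $\chi_3(\gamma)=1$. If $n\equiv\pm1\pmod4$, then $\gamma^3\equiv\mp I\pmod4$, so $\chi_4(\gamma)^{-1}=\chi_4(\gamma)^3=\chi_4(\mp I)$. Hence $v_1(\gamma)$ depends only on $n$.

Since $v_{r+1}=v_rv_1$, we get $|b_{r+1}(n)|=|b_r(n)|$. The relation $b_{-r}=\overline{b_r}$ completes the proof. ∎

Put $\beta=\|r\|$ and suppose first that $0<\beta<1/2$. The indicator function of the condition $\operatorname{tr}\gamma\equiv3\pmod6$ is a class function on $\mathrm{SL}_2(\mathbb Z/6)/\{\pm I\}$. Expand it as $\sum_\sigma c_\sigma\operatorname{tr}\sigma(\gamma)$ over the irreducible representations. The coefficient $c_{\mathbf 1}$ of the trivial representation is the mean of the indicator, so $c_{\mathbf 1}>0$.

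Each $v_\beta\otimes\sigma$ is a multiplier system of weight $\beta$. It is regular, since its eigenvalues at $U$ have the form $e(\beta/12+j/6)$.

We claim that $\frac\beta2(1-\frac\beta2)$ is an eigenvalue only when $\sigma$ is trivial. Let $y^{\beta/2}F$ be an eigenfunction with this eigenvalue. Then
$$F(z)=\sum_jF_j\,e\bigl((\beta/12+j/6)z\bigr),$$
and square integrability forces $F_j=0$ for $j<0$. Thus $F/\eta^{2\beta}$ is holomorphic, transforms by $\sigma$, and is bounded as $y\to\infty$. It is therefore bounded on $\mathbf H$. Its components are $\Gamma(6)$-invariant, hence constant, and so $\sigma$ is trivial. For trivial $\sigma$ the eigenspace is spanned by $y^{\beta/2}\eta^{2\beta}$.

All the other eigenvalues of these finitely many operators are strictly larger. Lemma 2.1(i) now gives
$$\sum_{n\equiv3\ (6)}b_\beta(n)\phi(\ell_n-L)\sim c_{\mathbf 1}\,\hat\phi\Bigl(\frac{i(1-\beta)}2\Bigr)X^{1-\beta}.$$
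By Cauchy–Schwarz,
$$\sum_{\substack{n\equiv3\ (6)\\|\ell_n-L|\leqslant1}}|b_\beta(n)|^2\gg X^{1-2\beta}. \tag{4.1}$$
Together with Lemma 4.1, this proves the proposition for $\beta>0$.

If $\beta=0$, then $|b_r(n)|=b_0(n)\geqslant|b_{\epsilon/2}(n)|$ on the progression. We apply (4.1) with $\epsilon/2$ in place of $\beta$. ∎

## §5. Theta series and the Weil representation

Let $a$ be an odd integer. Define $q$, a primitive character $\psi$ modulo $q$, and a sign by
$$
(q,\psi,\pm)=\begin{cases}\bigl(12,\ \left(\tfrac{12}{\cdot}\right),\ +\bigr)&\text{if }3\nmid a,\\[2pt]\bigl(4,\ \left(\tfrac{-4}{\cdot}\right),\ -\bigr)&\text{if }3\mid a.\end{cases}
$$
Thus $\psi(-1)=\pm1$. Call a prime $p\geqslant5$ *admissible* if $12p/q\equiv a\pmod{24}$. This places $p$ in one reduced residue class modulo $2q$.

Let $\mathcal V$ be the space of functions $f$ on $\mathbb F_p$ with $f(-j)=\pm f(j)$. It has dimension $(p\pm1)/2$. Let $\mu$ be the inverse of $2q$ modulo $p$, and put $W=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

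We use the following facts about $\mathrm{SL}_2(\mathbb F_p)$; see [Ge] and section 5.2 of [F-H]. The Weil representation restricts to an irreducible unitary representation $\omega$ on $\mathcal V$ with
$$\omega(U)f(j)=e(\mu j^2/p)f(j),\qquad\omega(W)f(j)=\text{const}\cdot\sum_le(-2\mu jl/p)f(l).$$
The group has exactly two irreducible representations of dimension $(p\pm1)/2$, and they have the same central character. Let $\pi_p$ be their direct sum, so that $\pi_p$ contains $\omega$. We pass to this sum because, away from the center, its character is a function of the trace.

**Lemma 5.1.** *If $\gamma\in \mathrm{SL}_2(\mathbb F_p)$ has trace $n$ and $\gamma\notin\{I,-I\}$, then*
$$\operatorname{tr}\pi_p(\gamma)=\xi_p(n):=\Bigl(\frac{n-2}p\Bigr)\pm\Bigl(\frac{n+2}p\Bigr).$$

**Proof:** Let $\zeta$ be an eigenvalue of $\gamma$. If $n^2\neq4$, let $\chi$ be the quadratic character of the torus containing $\zeta$. This torus is $\mathbb F_p^\times$ or the norm one subgroup of $\mathbb F_{p^2}^\times$. The character table gives the following values of $\operatorname{tr}\pi_p(\gamma)$.

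| sign | split | non-split | $n=2$ | $n=-2$ |
|---|---|---|---|---|
| $+$ | $2\chi(\zeta)$ | $0$ | $1$ | $\left(\frac{-1}p\right)$ |
| $-$ | $0$ | $-2\chi(\zeta)$ | $-1$ | $\left(\frac{-1}p\right)$ |

Since $n+2=(\zeta^{1/2}+\zeta^{-1/2})^2$, we have $\chi(\zeta)=\left(\frac{n+2}p\right)$ on both tori. Also $\left(\frac{n^2-4}p\right)$ is $1$ in the split case and $-1$ in the non-split case. Each entry of the table therefore equals $\xi_p(n)$. ∎

For $j\in\mathbb F_p$ define
$$\Theta_j(z)=\sum_{\nu\equiv j\ (p)}\psi(\nu)\,e\Bigl(\frac{\nu^2z}{2qp}\Bigr).$$
Then $\Theta=(\Theta_j)_j$ takes values in $\mathcal V$, and it decays exponentially as $y\to\infty$.

**Lemma 5.2.** *If $p$ is admissible, then $F=\eta^{-a}\Theta$ satisfies*
$$F(\gamma z)=(cz+d)^{(1-a)/2}\,\omega(\gamma)F(z)\qquad(\gamma\in \mathrm{SL}_2(\mathbb Z)).$$

**Proof:** Every integer prime to $q$ has square $1$ modulo $2q$. So if $\psi(\nu)\neq0$ and $\nu\equiv j\pmod p$, the Chinese remainder theorem gives
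$$e\Bigl(\frac{\nu^2}{2qp}\Bigr)=e\Bigl(\frac p{2q}\Bigr)e\Bigl(\frac{\mu j^2}p\Bigr)=e\Bigl(\frac a{24}\Bigr)e\Bigl(\frac{\mu j^2}p\Bigr).$$
This proves the formula for $\gamma=U$.

Next let $\vartheta_h(z)=\sum_{\nu\equiv h\ (qp)}e(\nu^2z/2qp)$. Poisson summation gives
$$\vartheta_h(-1/z)=\sqrt{\frac z{iqp}}\ \sum_{l\ (qp)}e\Bigl(-\frac{hl}{qp}\Bigr)\vartheta_l(z).$$
Here $e(-hl/qp)=e(-phl/q)\,e(-2\mu hl/p)$. Multiply by $\psi(h)$ and sum over the $h$ modulo $qp$ with $h\equiv j\pmod p$. Since $\psi$ is real and primitive, the resulting Gauss sum modulo $q$ is a constant multiple of $\psi(l)$. Hence
$$\Theta(-1/z)=\text{const}\cdot\sqrt z\ \omega(W)\Theta(z).$$
As $\eta(-1/z)=\sqrt{z/i}\,\eta(z)$, the formula holds for $\gamma=W$ up to a constant factor.

The values of $F$ span $\mathcal V$. Indeed, the series $\Theta_j$ for $0\leqslant j\leqslant(p-1)/2$ are nonzero and have disjoint sets of exponents, where $j=0$ is omitted if the sign is $-$. The weight $(1-a)/2$ is an integer, and $U,W$ generate $\mathrm{SL}_2(\mathbb Z)$. So $F$ transforms by a representation, which is $\omega$ times a character trivial at $U$. The abelianization of $\mathrm{SL}_2(\mathbb Z)$ is generated by $U$, so this character is trivial. ∎

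## §6. Weights near a half-integer: Proof of Proposition 2.3

We begin with three elementary bounds. Let $b^{(p)}(n)$ be the part of $b_0(n)$ that comes from classes which are scalar modulo $p$.

**Lemma 6.1.** *Let $n\geqslant3$ and let $p$ be an odd prime. Then:*

(i) $b_0(n)\ll\log^2n$;

(ii) $b^{(p)}(n)\ll p^{-1}\log^2n$, *and* $b^{(p)}(n)=0$ *unless* $p^2$ *divides* $n-2$ *or* $n+2$;

(iii) $b_r(n)-b_{r'}(n)\ll|r-r'|\,n\log^2n$.

**Proof:** The map $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)\mapsto[\gamma,\delta-\alpha,-\beta]$ identifies the classes of trace $n$ with the proper classes of integral binary quadratic forms of discriminant $n^2-4$. Sort the forms by their content $f$. Dirichlet's class number formula gives
$$b_0(n)=2\sum_f\frac1f\,L\bigl(1,\chi_{(n^2-4)/f^2}\bigr),$$
where $f$ runs over the positive integers for which $(n^2-4)/f^2$ is a discriminant. Each $L$-value is $O(\log n)$, which proves (i). A class that is scalar modulo $p$ has $p\mid f$, which proves (ii).

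For (iii) it suffices to show that $|\Psi|\leqslant n$ on classes of trace $n$. Each such class contains a word in $U$ and its transpose $U^t$ that begins with $UU^t$. The value of $\Psi$ is the number of letters $U$ minus the number of letters $U^t$; see [R-G], [B-vE]. The matrix $UU^t$ has positive entries and trace $3$, and each further letter increases the trace by at least $1$. So the length of the word is at most $n$. ∎

Now let $\beta=\|r\|\in(\frac13,\frac12]$. Replacing $r$ by $-r$ if necessary, we may write
$$r=\frac a2+\Bigl(\frac12-\beta\Bigr)$$
with $a$ odd. We may assume that $0<\epsilon<(3\beta-1)/2$. Put $Q=X^{\beta-\epsilon}$.

**Lemma 6.2.** *For large $L$, uniformly over the admissible primes $p\in[Q,2Q]$,*
$$\operatorname{Re}\sum_n\xi_p(n)\,b_r(n)\,\phi(\ell_n-L)\gg X^\beta .$$

**Proof:** We first move $r$ slightly in order to control the cusp. Since $12/p\geqslant2X^{-2}$, one of the numbers $r$ and $r+X^{-2}$ is at distance at least $X^{-2}/2$ from $(12/p)\mathbb Z$. Call it $r'$, and set
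$$k=r'+\frac{1-a}2=1-\beta+O(X^{-2}),\qquad v=v_{r'}\otimes\pi_p .$$
Then $\frac12\leqslant k<1$. By Lemma 5.2,
$$\eta^{2k-1}\Theta=\eta^{2r'}\cdot\eta^{-a}\Theta$$
is a nonzero holomorphic form of weight $k$ for $v_{r'}\otimes\omega$. It decays exponentially, because $2k-1\geqslant0$. Since $\pi_p$ contains $\omega$ and $\pi_p(-I)$ is scalar, $v$ is a multiplier system of weight $k$ having $\frac k2(1-\frac k2)$ as an eigenvalue.

The dimension of $v$ is at most $p+1$. The eigenvalues of $v(U)$ have the form $e(r'/12+j/p)$, so each is at distance $\gg X^{-2}$ from $1$. Thus $v$ is regular, and Lemma 2.1(ii) gives
$$\operatorname{Re}\sum_nb_v(n)\phi(\ell_n-L)\geqslant\tfrac12\hat\phi(0)X^\beta-O(p\log X).$$

By Lemma 5.1,
$$b_v(n)=\xi_p(n)b_{r'}(n)+O\bigl(p\,b^{(p)}(n)\bigr).$$
There are $O(X/p^2)$ integers $n$ with $2<n\ll X$ for which $p^2$ divides $n-2$ or $n+2$. By Lemma 6.1(ii), the error terms therefore sum to $O(Xp^{-2}\log^2X)$. By Lemma 6.1(iii), replacing $r'$ with $r$ changes the sum by $O(\log^2X)$. The total error is
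$$O\bigl(X^{\beta-\epsilon}\log X+X^{1-2\beta+2\epsilon}\log^2X\bigr),$$
which is $o(X^\beta)$ by our choice of $\epsilon$. ∎

The multiplicative large sieve ([I-K], Theorem 7.13) implies that
$$\sum_{2<p\leqslant2Q}\Bigl|\sum_{1\leqslant l\leqslant Y}z_l\Bigl(\frac lp\Bigr)\Bigr|^2\leqslant(Y+4Q^2)\sum_l|z_l|^2$$
for arbitrary complex numbers $z_l$. Apply this to the sequence $b_r(n)\phi(\ell_n-L)$, once with $l=n-2$ and once with $l=n+2$. Since $Q^2\leqslant X$, we obtain
$$\sum_{\substack{Q\leqslant p\leqslant2Q\\p\text{ admissible}}}\Bigl|\sum_n\xi_p(n)b_r(n)\phi(\ell_n-L)\Bigr|^2\ll X\,B_r(L).$$
There are $\gg Q/\log X$ primes in the outer sum. By Lemma 6.2, each contributes $\gg X^{2\beta}$. Hence
$$B_r(L)\gg\frac{X^{3\beta-1-\epsilon}}{\log X}.$$
As $\epsilon$ is arbitrarily small, this proves Proposition 2.3 and completes the proof of Theorem 1.1. ∎

## §7. Variable fields: Proof of Theorem 1.3

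Let $M$ and $P$ be as in Theorem 1.3. Define $b_A(n)$ by (2.2) with $\exp(-i\int_\gamma A)$ in place of $\operatorname{tr}v(\gamma)$, and define $B_A(L)$ accordingly. We need replacements for the trace formula and for the small eigenvalue. For the first we use the Hadamard parametrix on the universal cover, following Bérard [Bé] and Jakobson, Polterovich and Toth [J-P-T].

**Proposition 7.1.** *For any smooth real $A$ and $V$, the spectrum of $P$ satisfies (3.2) with $b=b_A$ and some $C_0=C_0(M,A,V)$.*

**Proof:** In this proof, $C$ denotes constants depending on $M$, $A$ and $V$. Lift $P$ to $\mathbf H$. For $z,w\in\mathbf H$, let $\rho$ be their distance and let $\varphi(z,w)=\int_w^zA$, taken along the geodesic.

The operator $P_w=e^{i\varphi}Pe^{-i\varphi}$, acting in $z$, has vector potential $A-d_z\varphi$. This potential vanishes in the radial direction. So for a radial function $K$,
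$$P_w(fK)=(P_wf)K+f\Delta_0K-2\,\partial_\rho f\,\partial_\rho K .$$
For $u>0$ consider the distributions
$$K_l=\frac{(\cosh u-\cosh\rho)_+^{\,l-1/2}}{2\sqrt{2\pi}\ \Gamma(l+1/2)} .$$
Here $K_0$ is the classical kernel of $\sin(u\sqrt{\Delta_0-1/4})/\sqrt{\Delta_0-1/4}$ on $\mathbf H$. Differentiation gives
$$\partial_\rho K_l=-\sinh\rho\,K_{l-1},\qquad(\partial_u^2+\Delta_0-\tfrac14)K_l=2l\cosh\rho\,K_{l-1}+l(l-1)K_l .$$
Put $a_0=1$. Integrating along the geodesic from $w$ to $z$, define
$$a_l=-\frac1{2\sinh^l\rho}\int_0^\rho\sinh^{l-1}\rho'\,\bigl(P_w+(l-1)(l-2)\bigr)a_{l-1}\,d\rho'\qquad(l\geqslant1).$$
With this choice the coefficients of $K_0,\dots,K_6$ cancel, and we find
$$(\partial_u^2+P_w-\tfrac14)\sum_{l=0}^7a_lK_l=\bigl((P_w+42)a_7\bigr)K_7. \tag{7.1}$$

In the hyperboloid model, the geodesic from $w$ to $z$ is
$$s\mapsto\frac{\sinh((1-s)\rho)\,w+\sinh(s\rho)\,z}{\sinh\rho}\qquad(0\leqslant s\leqslant1),$$
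and the coefficients here are smooth functions of $\cosh\rho$. The lifts of $A$ and $V$ have bounded covariant derivatives of every order. Substituting $\rho'=s\rho$, we see by induction that $\varphi$ and the $a_l$ are smooth on $\mathbf H\times\mathbf H$, and that their derivatives of any fixed order are $O(e^{C\rho})$.

Sum $e^{-i\varphi}\sum_{l\leqslant7}a_lK_l$ over the pairs $(\gamma z,w)$ with $\gamma\in\Gamma/\{\pm I\}$. Only $O(e^u)$ terms are nonzero. The result is a kernel on $M\times M$ with the same Cauchy data at $u=0$ as the kernel of
$$E(u)=\frac{\sin(u\sqrt{P-1/4})}{\sqrt{P-1/4}} .$$
By (7.1), it solves the wave equation up to a source whose $C^6$ norm is $O(e^{Cu})$.

By the spectral theorem, $E(u)$ and $E'(u)$ have norm $O(e^{Cu})$ on the Sobolev space $H^6(M)$. Duhamel's formula and Sobolev embedding then show that the difference between the two kernels is continuous and $O(e^{Cu})$, together with its first two $u$-derivatives.

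Since $\hat g_\tau(t)=-2\int_0^\infty g_\tau'(u)\,t^{-1}\sin(ut)\,du$, we have
$$\sum_j\hat g_\tau(t_j)=-2\int_0^\infty g_\tau'(u)\int_ME(u,z,z)\,\frac{dx\,dy}{y^2}\,du . \tag{7.2}$$
The difference just estimated and the identity element contribute to the inner integral a function of $C^2$ norm $O(e^{CL})$ on $[1,L+2]$. After two integrations by parts, their contribution to (7.2) is $O(e^{CL}/\tau)$.

Now fix a hyperbolic class $\{\gamma\}$ of length $\ell\leqslant L+2$, and unfold its contribution to $\langle\gamma_0\rangle\backslash\mathbf H$. Let $s$ be arc length along the axis, and let $\xi$ be the hyperbolic sine of the signed distance to the axis. The area element is $ds\,d\xi$, and
$$\cosh\rho(\gamma z,z)=\cosh\ell+2\sinh^2(\ell/2)\,\xi^2 .$$
Put
$$f_l(\xi)=\int_0^{\ell(\gamma_0)}(e^{-i\varphi}a_l)(\gamma z,z)\,ds,\qquad Y=\cosh u-\cosh\ell .$$
The contribution of the class to the inner integral in (7.2) is zero for $u<\ell$. For $u>\ell$, a substitution shows that it equals
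$$R_\gamma(u)=\sum_{l=0}^7\frac{Y^l}{4\sqrt\pi\,\Gamma(l+\frac12)\sinh(\ell/2)}\int_0^\pi f_l\Bigl(\frac{\sqrt Y\cos\alpha}{\sqrt2\sinh(\ell/2)}\Bigr)\sin^{2l}\alpha\,d\alpha .$$
Only the even part of $f_l$ contributes, so each integral is a smooth function of $Y\geqslant0$. Hence $R_\gamma$ has $C^2$ norm $O(e^{CL})$ on $[\ell,L+2]$. Moreover
$$R_\gamma(\ell)=\frac{f_0(0)}{4\sinh(\ell/2)}=\frac{\ell(\gamma_0)\exp(-i\int_\gamma A)}{4\sinh(\ell/2)} .$$
Integrating by parts twice, we obtain
$$-2\int_\ell^\infty g_\tau'(u)R_\gamma(u)\,du=2R_\gamma(\ell)g_\tau(\ell)+O(e^{CL}/\tau).$$
There are $O(e^L)$ such classes, and $2\sinh(\ell_n/2)=\sqrt{n^2-4}$. Summing over the classes proves (3.2). ∎

The small eigenvalue is replaced by a Pollicott–Ruelle resonance.

**Proposition 7.2.** *There are $m\in\mathbb N$ and $\epsilon_0>0$, depending only on $M$, such that $\|A\|_{C^m}<\epsilon_0$ implies $B_A(L)>e^{L/4}$ for arbitrarily large $L$.*

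**Proof:** Let $\mathcal X$ generate the geodesic flow, and regard $A$ as a function on the unit tangent bundle. We use two results on Anosov flows.

(a) There is an anisotropic Sobolev space $\mathcal H$ such that, for $\|A\|_{C^0}\leqslant1$ and $\operatorname{Re}\lambda>-1$, the operator $\mathcal X+iA+\lambda$ is Fredholm from the domain of $\mathcal X$ in $\mathcal H$ to $\mathcal H$. Its inverse is meromorphic in $\lambda$, and the poles are called resonances. Multiplication by $A$ has norm $O(\|A\|_{C^m})$ on $\mathcal H$, for some $m$. See [F-S] and section 3 of [D-Z].

(b) The series
$$Z_A(\lambda)=\sum_{\{\gamma\}:\ \operatorname{tr}\gamma>2}\frac{\ell(\gamma_0)\exp(-i\int_\gamma A)}{4\sinh^2(\ell(\gamma)/2)}\,e^{-\lambda\ell(\gamma)}=\sum_n\frac{b_A(n)}{\sqrt{n^2-4}}\,e^{-\lambda\ell_n}$$
continues meromorphically and has a pole at every resonance. See Theorem 4 of [D-G].

For $A=0$, the constant functions show that $\lambda=0$ is a resonance. Choose a circle about $0$, of radius less than $1/8$, that meets no resonance for $A=0$. The integral of the resolvent around this circle is nonzero. By (a) and a Neumann series, it remains defined and nonzero when $\|A\|_{C^m}$ is small. By (b), $Z_A$ then has a pole in $|\lambda|<1/8$.

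Suppose that $B_A(L)\leqslant e^{L/4}$ for all large $L$. By Cauchy–Schwarz,
$$\sum_{|\ell_n-L|\leqslant1}\frac{|b_A(n)|}{\sqrt{n^2-4}}\ll e^{-L/2}\cdot e^{L/4}\cdot e^{L/8}=e^{-L/8}.$$
Then $Z_A$ is holomorphic in $\operatorname{Re}\lambda>-1/8$, which is a contradiction. ∎

**Proof of Theorem 1.3:** Let $C_0$ be as in Proposition 7.1, and take a large $L$ as in Proposition 7.2. Set
$$T=e^{(C_0+1)L},\qquad c=\frac1{5(C_0+1)},$$
so that $T^c=e^{L/5}$. Proposition 3.1 gives
$$\delta^2e^{L/4}\ll\Sigma^2(T,\delta)+e^{-2L}\qquad(0<\delta\leqslant1/\log T).$$
For $\delta\geqslant T^{-c}$ the last term is negligible. Hence $\Sigma^2(T,\delta)\geqslant\delta^2T^c$ when $L$ is large. ∎

## §8. Examples

Take first the modular group in weight $1/4$, with the multiplier of $\eta^{1/2}$. Here $\theta(1/4)=1/2$. A window of length $\delta=T^{-1/8}$ contains about $T^{7/8}$ eigenvalues. Theorem 1.1 shows that the variance of this number is $\gg T^{1/4-\epsilon}$, whereas (1.1) allows only $O(\log T)$. Our exponent $\theta(r)$ is smallest at $\|r\|=2/5$, where Propositions 2.2 and 2.3 give the same bound.

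Next let $\Gamma$ be as in Theorem 1.3, and let $f$ be a holomorphic form of weight two for $\Gamma$. Its modular symbols define the unitary character
$$\chi_f(\gamma)=\exp\Bigl(i\operatorname{Re}\int_z^{\gamma z}f(w)\,dw\Bigr),$$
and every unitary character of $\Gamma/\{\pm I\}$ arises in this way. The function $\exp(i\operatorname{Re}\int_{z_0}^zf)$ transforms by $\chi_f$. Its Rayleigh quotient is
$$\Lambda=\frac1{|M|}\int_M|f(z)|^2\,dx\,dy,$$
so the lowest eigenvalue is at most $\Lambda$. If $\Lambda<3/16$, Theorem 1.2 therefore gives
$$\Sigma^2(T,\delta)\gg\delta^2\,T^{\,2\sqrt{1-4\Lambda}-1}\qquad\text{for }\ \frac1T\leqslant\delta\leqslant\frac1{\log T}.$$
This describes an explicit open set of Aharonov–Bohm fluxes for which (1.1) fails.

Two questions remain open. We do not know the true order of the mean square of $S(t)$ for a general real weight, and we do not claim that $\theta(r)$ is optimal. It would also be interesting to decide whether a power lower bound can hold for a multiplier system that has no eigenvalue below $3/16$ on any congruence subgroup, apart from the arithmetic multipliers of half-integral weight.
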